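\documentclass[a4paper,10pt,twoside]{amsart}
\usepackage{amssymb,stmaryrd,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}\newcommand{\HH}{\mathbb H}\newcommand{\E}{\mathbb E}
\newcommand{\g}{\gamma}\newcommand{\G}{\Gamma}\newcommand{\e}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}_2}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\nn}[1]{\mathopen{\interleave}#1\mathclose{\interleave}}
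\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}

\begin{document}
\title[Geodesics and homology in short intervals]{Equidistribution of geodesics on homology classes in optimally short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the homology of closed geodesics of nearly equal length on a compact Shimura curve over $\Q$. We prove that the Phillips--Sarnak asymptotics, the local limit theorem and equidistribution on sets with asymptotic density all hold for the geodesics with length in $(T,T+h]$, as soon as $h\ge e^{-(1/2-\e)T}$. The exponent $1/2$ is optimal, while the trace formula reaches $1/4$. The proof rests on a local limit theorem for the geodesics of a single length, valid for almost all lengths in every such interval.
\end{abstract}
\maketitle

\section{Introduction}
On a compact hyperbolic surface $M$ of genus $g>1$, the number $\pi(T)$ of oriented prime closed geodesics $\g$ of length $l_\g\le T$ satisfies
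\begin{equation}\label{pgt}
\pi(T)\sim e^T/T
\end{equation}
by the theorem of Huber \cite{Hu} and Selberg. Phillips and Sarnak \cite{PS} showed that each homology class receives a proportion $\sim(g-1)^gT^{-g}$ of these geodesics. Sharp \cite{Sh} found the Gaussian dependence on the class, and Petridis and Risager \cite{PR} proved equidistribution on sets of classes that have a density. In this paper we ask how much averaging over the length these results need.

Identify $H_1(M,\Z)$ with $\Z^{2g}$ and write $\phi(\g)$ for the class of $\g$. Let $\omega_1,\dots,\omega_{2g}$ be the dual basis of harmonic forms. Its Gram matrix $N$ has determinant $1$. We put $\norm{\alpha}_M^2=\ip{\alpha}{N^{-1}\alpha}$, $\sigma^{-2}=2\pi(g-1)$ and
\[
G_T(\alpha)=(2\pi\sigma^2T)^{-g}e^{-\norm{\alpha}_M^2/2\sigma^2T}.
\]
Let $\pi(T,h)$ count the prime geodesics with $T<l_\g\le T+h$. Let $\pi_\alpha(T,h)$ and $\pi_A(T,h)$ count those among them with $\phi(\g)=\alpha$ and with $\phi(\g)\in A$.

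From now on $M=\G\backslash\HH$ is a \emph{Shimura curve}. This means that $\G\ni-1$ is a congruence subgroup of the group of norm one units in a maximal order of an indefinite division quaternion algebra $B$ over $\Q$, and that $\G/\{\pm1\}$ is torsion-free.

\begin{theorem}\label{main}
Let $\e>0$. Uniformly for $e^{-(1/2-\e)T}\le h\le1$ we have
\[
\sup_{\alpha\in\Z^{2g}}T^g\abs{\frac{\pi_\alpha(T,h)}{\pi(T,h)}-G_T(\alpha)}\to0,\qquad\text{as }T\to\infty.
\]
In particular, for every fixed $\alpha$,
\[
\pi_\alpha(T,h)\sim(g-1)^g(e^h-1)\frac{e^T}{T^{g+1}}.
\]
\end{theorem}

\begin{corollary}\label{sets}
Suppose that $A\subseteq\Z^{2g}$ has asymptotic density $d(A)$ in the balls of $\norm{\cdot}_M$. Then $\pi_A(T,h)/\pi(T,h)\to d(A)$ in the same range of $h$.
\end{corollary}

\begin{remark}
The exponent $1/2$ cannot be increased. Every length has the form $T_t=2\operatorname{arcosh}(t/2)$, where the integer $t>2$ is the trace. So there are arbitrarily large $T$ with $\pi(T,e^{-T/2})=0$.
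\end{remark}

We obtain Theorem \ref{main} from a result about individual lengths. Let $m(t)$ be the number of prime geodesics of trace $t$, and $m_\alpha(t)$ the number of these in the class $\alpha$. For $\theta\in\R^{2g}/\Z^{2g}$ let $\chi_\theta(\g)=e^{2\pi i\ip{\theta}{\phi(\g)}}$, and let $\Phi_t(\theta)$ be the mean of $\chi_\theta$ over the prime geodesics of trace $t$. The $\theta$ for which $\chi_\theta$ is trivial on a congruence subgroup form a finite group $Z$. The congruence obstructions are recorded by
\[
\mathfrak S_t(\alpha)=\sum_{\theta\in Z}\Phi_t(\theta)e^{-2\pi i\ip{\theta}{\alpha}}\in[0,\abs Z].
\]

\begin{theorem}\label{single}
Let $\e,\eta>0$. There is a finite union $\mathcal R$ of residue classes, of density at least $1-\eta$, such that
\begin{equation}\label{llt}
\sup_{\alpha\in\Z^{2g}}T_t^{\,g}\abs{\frac{m_\alpha(t)}{m(t)}-\mathfrak S_t(\alpha)G_{T_t}(\alpha)}\le\eta
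\end{equation}
holds for all but $O(X^\e)$ of the $t\le X$ in $\mathcal R$ with $m(t)\ge t/(\log t)^{g+2}$. In every interval as in Theorem \ref{main}, all but a proportion $o(1)$ of the geodesics have a trace satisfying \eqref{llt}.
\end{theorem}

\begin{remark}
In the variable $x=e^T$, Theorem \ref{main} concerns intervals $[x,x+x^{1/2+\e}]$. The trace formula with characters, as used in \cite{PS,PR}, has error $x^{3/4}$ up to logarithms and so needs intervals of length $x^{3/4+\e}$. Shorter intervals are known for congruence data. Bykovskii \cite{By} reached $x^{1/2+\e}$ for the total count on the modular surface, and Acosta Reche \cite{AR} went below $x^{3/4}$ in the Chebotarev theorem for congruence covers. These results use the class number formula, which sees only the finitely many $\chi_\theta$ with $\theta\in Z$.

Nordentoft \cite{No} studied sums of homology classes of geodesics with a given discriminant. Kim and Lee \cite{KL} recently proved a central limit theorem for modular symbols with a single denominator, the analogue of a single trace for geodesics joining cusps. A central limit theorem concerns $\theta=O(T^{-1/2})$, whereas \eqref{llt} needs cancellation on the whole character torus.
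\end{remark}

\begin{remark}
The idea of the proof is that one biased character produces a great many. At a split prime the geodesics of trace $t$ are permuted by Hecke translation. A bias of $\chi_\theta$ therefore passes to its translates, and then to their products. In Section \ref{characters} we show that the quotient of two such products almost always has a uniform spectral gap. In Section \ref{traces} we show that $X^\e$ traces cannot support so many biased characters.

Amplification by products goes back to Linnik's work on the least non-residue. Multiplying non-congruence objects by Hecke translation is also a key step of Calegari, Dimitrov and Tang \cite{CDT}. Lemmas \ref{basic} and \ref{equi} adapt Linnik's ergodic method as presented in \cite{ELMV}, and Lemma \ref{operator} is a variant of an inequality of Haagerup \cite{Ha}. The new ingredients are Propositions \ref{gap} and \ref{sieve}.
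\end{remark}

\begin{remark}
We do not prove \eqref{llt} for every large trace of high multiplicity. The method needs control of slightly more than half of each geodesic, and a single trace falls just short of this. It also says nothing about non-arithmetic surfaces.
\end{remark}

\section{Hecke translates of characters}\label{characters}
Let $G$ be the algebraic group of norm one elements of $B$. Then $G(\R)=\SL(\R)$ and $\G=G(\Q)\cap K$ for a compact open subgroup $K$ of $G(\A_f)$. Fix a finite set $\Sigma$ of primes, containing $2,3,5$ and the primes ramified in $B$, such that $K=K_\Sigma\times\prod_{p\notin\Sigma}K_p$ with $K_p=\SL(\Z_p)$. These $K_p$ are perfect, and $K$ has finite abelianization. By strong approximation the $\chi_\theta$ with $\theta\in Z$ extend to $K$, so $Z$ is indeed finite.

Strong approximation also identifies functions on congruence quotients of $\SL(\R)$ with functions on $Y=G(\Q)\backslash G(\A)$. On these $G(\A_f)$ acts by $(xf)(y)=f(yx)$. Integrals and $L^2$-norms refer to the invariant probability measure. We write
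\[
a(s)=\operatorname{diag}(e^{s/2},e^{-s/2})\in\SL(\R),\qquad a_p=\operatorname{diag}(p,p^{-1})\in\SL(\Q_p),
\]
and $n^+(\cdot)$, $n^-(\cdot)$ for upper and lower unipotent matrices.

We use two standard consequences of \cite{Se,JL,GJ,CHH}. Every congruence quotient of $\HH$ has $\lambda_1\ge3/16$. If $p\notin\Sigma$, and $f,f'\in L^2(Y)$ have mean zero and are fixed by the kernel of $K_p\to\SL(\Z/p)$, then
\begin{equation}\label{decay}
\abs{\ip{a_p^jf}{f'}}\le Cp^{3-\abs j/4}\norm f\norm{f'}.
\end{equation}

The letters $c,C$ denote positive constants depending only on $M$. We let $T\to\infty$, and $S$ is a set of $r$ primes outside $\Sigma$, each at most $(\log T)^3$. The number $r$ is fixed. The symbols $\ll$ and $o(\cdot)$ may depend on $M$, $\e$ and $r$, but not on $S$. We put
\[
J=\lceil\sqrt T\rceil,\quad R=\lceil\log^2T\rceil,\quad
\mathcal T=\Big\{\prod_{p\in S}a_p^{j_pR}:1\le j_p\le J\Big\},\quad\nabla_S=\prod_{p\in S}(a_p-1).
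\]

\subsection{A norm on characters}
Let $\mathcal X$ be the group of unitary characters of congruence subgroups, two being identified if they agree on a congruence subgroup. We write $\mathcal X$ additively. The group $G(\A_f)$ acts on it: if $\xi$ is defined on $G(\Q)\cap K'$, choose $\beta\in G(\Q)\cap xK'$ and put $(x\xi)(\g)=\xi(\beta^{-1}\g\beta)$ on $G(\Q)\cap xK'x^{-1}$.

A \emph{section} of $\xi$ is a measurable function $f$ on $\HH$ with $f(\g z)=\xi(\g)f(z)$ on some congruence subgroup. We view it on $\SL(\R)$ and put $D_\rho(f)=\norm{f(\cdot\,a(\rho))-f}$. Define
\[
\nn\xi=\inf\{D_1(u):u\text{ a section of }\xi,\ \abs u=1\}.
\]
This function is even, subadditive, at most $2$, and $G(\A_f)$-invariant.

Let $\mathcal M_\rho$ be the self-adjoint operator of averaging over circles of radius $\rho$, so that $D_\rho(f)^2=2\norm f^2-2\ip{\mathcal M_\rho f}{f}$. For $\rho\ge1$ it multiplies a Laplace eigenfunction of eigenvalue $\lambda$ by a number of modulus at most $e^{-c\rho\min(\lambda,1)}$. In particular, functions on congruence quotients of $\HH$ satisfy
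\begin{equation}\label{poincare}
\norm{f-\textstyle\int f}\le CD_1(f).
\end{equation}

\begin{lemma}\label{normlemma}
\begin{enumerate}
\item For $\rho\ge1$, the norm of $\mathcal M_\rho$ on sections of $\xi$ is at most $e^{-c\rho\nn\xi^2}$.
\item If $\nn\xi\le c$, then $\xi$ has a canonical section $u_\xi$ of modulus one, defined up to a constant factor, with $D_1(u_\xi)\le C\nn\xi$. Its formation commutes with the action of $G(\A_f)$.
\item If $\nn\xi=0$, then $\xi=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda(\xi)$ be the infimum of the Laplace eigenvalues on sections of $\xi$, over all levels. The bound on $\mathcal M_1$ gives $\nn\xi^2\ge c\min(\lambda(\xi),1)$. For the converse we round an eigenfunction, as in \cite{BSS}. Let $f$ have eigenvalue $\lambda$ and norm one. Then $D_1(\abs f)\le D_1(f)\le\sqrt\lambda$, so $\norm{\abs f-1}\le C\sqrt\lambda$ by \eqref{poincare}. Hence $u=f/\abs f$, defined almost everywhere, has $\norm{u-f}\le C\sqrt\lambda$ and $D_1(u)\le C\sqrt\lambda$. Thus $\nn\xi^2\asymp\min(\lambda(\xi),1)$, which gives (i).

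If $f,f'$ are two normalized eigenfunctions with small eigenvalues, \eqref{poincare} shows that $u\overline{u'}$ is close to a constant. So $f$ and $f'$ are not orthogonal. There is therefore at most one small eigenvalue over all levels, and it is simple. Its eigenfunction gives $u_\xi$. If $\nn\xi=0$ this eigenfunction is constant, which gives (iii).
\end{proof}

\subsection{Sums of translates}
We first show that small characters behave like orthogonal vectors when they are far apart in the tree of $\SL(\Q_p)$. Fix $p\in S$ and write $a=a_p$, $K^{(i)}=a^iK_pa^{-i}$.

\begin{lemma}\label{additive}
There is $c_0>0$, depending only on $M$, with the following property for large $T$. If $\xi_j\in\mathcal X$ is fixed by $K^{(jR)}\cap K^{(jR+1)}$ for $1\le j\le J$, and $Q=\sum_j\nn{\xi_j}^2\le c_0$, then $\nn{\sum_j\xi_j}^2\ge cQ$.
\end{lemma}
\begin{proof}
Let $P^\pm$ be the upper and lower triangular subgroups of $K_p$. Suppose that $f\in L^2(Y)$ is fixed by $a^iP^+a^{-i}$ and $f'$ by $a^{i'}P^-a^{-i'}$, where $i'-i\ge R-1$. Consider the Iwahori subgroups $I^\pm=P^\pm n^\mp(p\Z_p)$. As $a^in^-(p\Z_p)a^{-i}$ fixes $f'$, averaging $f$ over $a^iI^+a^{-i}$ does not change $\int ff'$. In the same way we may then average $f'$ over $a^{i'}I^-a^{-i'}$. Now \eqref{decay} gives
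\begin{equation}\label{markov}
\abs{\textstyle\int ff'-\int f\int f'}\le2^{-R/5}\norm{f-1}\norm{f'-1}.
\end{equation}

Let $\rho\ge1$ be an integer, $u_j=u_{\xi_j}$ and $f_j=u_j(\cdot\,a(\rho))\overline{u_j}$. Since $u_j$ is canonical, $f_j$ is a function on $Y$ fixed by the stabilizer of $\xi_j$. By Lemma \ref{normlemma},
\[
\norm{f_j-1}\le C\rho\nn{\xi_j},\qquad1-C\rho^2\nn{\xi_j}^2\le\textstyle\int f_j\le e^{-c\rho\nn{\xi_j}^2}.
\]
Applying \eqref{markov} to $f_1\cdots f_{j-1}$ and $f_j$ for each $j$, we get
\[
\textstyle\int\prod_jf_j=\prod_j\int f_j+O(2^{-R/5}\rho^2JQ).
\]
Put $u=\prod_ju_j$. If $c_0$ is small in terms of $\rho$ and $T$ is large, it follows that $D_1(u)^2\le CQ$ and $D_\rho(u)^2\ge c\rho Q$, with $c,C$ independent of $\rho$.

Let $v$ be any section of $\sum_j\xi_j$ of modulus one. By \eqref{poincare} applied to $u\overline v$, the section $u$ is within $C(D_1(u)+D_1(v))$ of $zv$ for some $\abs z\le1$. Hence
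\[
\sqrt{c\rho Q}\le D_\rho(u)\le(\rho+C)D_1(v)+C\sqrt Q.
\]
Fixing $\rho$ large enough we obtain $D_1(v)\ge c\sqrt Q$.
\end{proof}

\begin{lemma}\label{oneprime}
Let $\xi=\sum_{j=1}^Ja^{jR}\psi_j$, where each $\psi_j\in\mathcal X$ is fixed by $K_p$. For large $T$,
\[
\nn\xi^2\ge c\min\Big(1,\sum_j\nn{(a-1)\psi_j}^2\Big).
\]
\end{lemma}
\begin{proof}
Fix $j$, put $i=jR$, and let $\tau_j=\sum_{j'\ge j}a^{j'R}\psi_{j'}$. The group $n^-(p^{-2i}\Z_p)$ fixes $\tau_j$. The group $n^+(p^{2i-1}\Z_p)$ fixes $\xi-\tau_j$, so its elements move $\tau_j$ by at most $2\nn\xi$. With $w(z)=n^+(z)n^-(-1/z)n^+(z)$ we have $a=w(p^{2i})w(p^{2i-1})^{-1}$. Therefore
\[
\nn{(a-1)\tau_j}\le8\nn\xi.
\]
In particular each $\xi_j=a^{jR}(a-1)\psi_j$ has norm at most $16\nn\xi$. We may assume that $(16\nn\xi)^2\le c_0/2$. Then some tail $\sum_{j'\ge j}\nn{\xi_{j'}}^2$ lies between $\min(c_0/2,\sum_{j'}\nn{\xi_{j'}}^2)$ and $c_0$. Apply Lemma \ref{additive} to $(a-1)\tau_j=\sum_{j'\ge j}\xi_{j'}$.
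\end{proof}

It is essential that the constant $c_1$ in the next result does not depend on $r$.

\begin{proposition}\label{gap}
There are $c_1=c_1(M)>0$ and $C_1=C_1(M,r)$ with the following property for large $T$. Let $\xi=\sum_{x\in\mathcal T}n_x\,x\chi_\theta$ with $n_x\in\Z$, and suppose that $m$ of the $n_x$ equal $\pm1$. If $m\nn{\nabla_S\chi_\theta}^2\ge C_1$, then $\nn\xi\ge c_1$.
\end{proposition}
\begin{proof}
Put $d=\nn{\nabla_S\chi_\theta}^2\le4$. Let $m_{p,j}$ count those of the $m$ points $x$ that have $j_p=j$. We apply Lemma \ref{oneprime} first at $p$ and then at the other primes of $S$. Taking its constant $c\le1$, we get
\[
\nn\xi^2\ge c\min\Big(1,c^{r-1}\sum_j\min(1,m_{p,j}d)\Big).
\]
We are done if the sum over $j$ is at least $H=c^{1-r}$ for some $p$. Otherwise, for each $p$, fewer than $H$ indices $j$ have $m_{p,j}d\ge1$, and the other indices account for fewer than $H/d$ points. Then $m<H^r+rH/d$, which is excluded by $C_1=4H^r+rH$.
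\end{proof}

\subsection{Detecting non-congruence characters}
The section $\exp(2\pi i\int\ip\theta\omega)$ shows that $\nn{\chi_\theta}\le C\abs\theta$. So $\theta\mapsto\nn{\nabla_S\chi_\theta}$ is continuous, even and subadditive. We note that
\begin{equation}\label{linear}
\text{such a function, if it vanishes exactly on $Z$, is $\gg\dist(\theta,Z)$.}
\end{equation}
Indeed, it is $Z$-periodic, and near $0$ we may replace $\theta$ by an integer multiple lying in a fixed small annulus.

\begin{lemma}\label{isogeny}
Let $P=\max S$. There is a non-singular integer matrix $A_S$ such that $\nn{\nabla_S\chi_\theta}\ge cP^{-3r}\dist(A_S\theta,Z)$. In particular $Z_S=\{\theta:\nabla_S\chi_\theta=0\}$ is finite.
\end{lemma}
\begin{proof}
On $K_p$-fixed elements, the Hecke operator of $K_pa_pK_p$ minus its degree $p(p+1)$ is a sum of $p(p+1)$ terms $k(a_p-1)$ with $k\in K_p$. It acts on $H^1(M,\Z)$ by a non-singular matrix, since a harmonic form in its kernel would be fixed by $a_p$, contrary to \eqref{decay}. Let $A_S$ be the product of these matrices. Then $\nn{\chi_{A_S\theta}}\le P^{3r}\nn{\nabla_S\chi_\theta}$. Now apply \eqref{linear} to $\nn{\chi_\theta}$.
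\end{proof}

We need three known facts about $G$. Every non-central normal subgroup of $G(\Q)$ is open in the congruence topology \cite[Chapter 9]{PlR}. The metaplectic kernel $M(\{\infty\},G)$ is trivial, i.e., a central extension of $G(\A_f)$ by the circle splits if it splits over $G(\Q)$ \cite{PrR1}. If $V\supseteq\Sigma$ is finite, every finite index subgroup of the group of elements of $G(\Q)$ integral at the primes in $V$ is a congruence subgroup \cite{PrR1,PrR2}.

\begin{lemma}\label{csp}
If $0\ne\xi\in\mathcal X$ has finite order, then $a_p\xi\ne\xi$ for infinitely many $p$.
\end{lemma}
\begin{proof}
Otherwise, since $K_p$ and $a_p$ generate $G(\Q_p)$, there is a finite $V\supseteq\Sigma$ such that $G(\A_f^V)$ fixes $\xi$ and all its translates. The arithmetic completion of $G(\Q)$ is an extension of $G(\A_f)$ by the congruence kernel, and $\xi$ is a non-trivial character of this kernel. Dividing by the common kernel of the translates of $\xi$ we obtain an extension
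\[
1\to\mathcal C\to\mathcal G\to G(\A_f)\to1,
\]
in which $G(\Q)$ is dense in $\mathcal G$. The compact group $\mathcal C$ is central in the preimage $H$ of $G(\A_f^V)$.

Let $H'$ be the closure of $[H,H]$. Then $\mathcal G/H'$ is an extension of $G_V=\prod_{p\in V}G(\Q_p)$ by $\mathcal C/(\mathcal C\cap H')$. By the third fact the map $G(\Q)\to\mathcal G/H'$ is continuous for the topology of $G_V$. It thus extends to a continuous section with dense image, and so $\mathcal C\subseteq H'$. An element of $\mathcal G$ above $G_V$ commutes with $H$ modulo $\mathcal C$, hence it centralizes $H'$. Therefore $\mathcal C$ is central in $\mathcal G$.

By the second fact $\xi$ extends to a continuous character of $\mathcal G$. By the first, its restriction to $G(\Q)$ is continuous in the congruence topology. So $\xi$ is trivial on $\mathcal C$, a contradiction.
\end{proof}

\section{Counting closed geodesics with given traces}\label{traces}
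We may assume that $\e\le1/10$. Put $\delta=\e/10$ and $X=e^{T/2}$. We call a probability measure on the integers in $[X,2X]$ \emph{admissible} for $S$ if every atom has mass at most $X^{-\e}$ and every $t$ in its support satisfies:
\begin{enumerate}
\item $m(t)\ge t/(\log t)^{g+2}$;
\item $t^2-4$ is a non-zero square modulo every $p\in S$;
\item $t^2-4$ has no divisor $f^2$ with $f>X^{1-3\delta}$.
\end{enumerate}
Condition (iii) excludes only $O(X^{6\delta}T)$ values, as each Pell equation $t^2-df^2=4$ has $O(T)$ solutions with $t\le2X$. When (ii) holds we say that $t$ \emph{splits} at $S$. Note that $T_t=T+O(1)$.

For such $t$, fix a root $\e_p\in\Z_p$ of $z^2-tz+1$ for each $p\in S$. Consider the $y\in G(\A)$ for which there is $\g\in G(\Q)$ such that $y^{-1}\g y$ equals $a(T_t)$ at infinity, equals $\operatorname{diag}(\e_p,\e_p^{-1})$ at $p\in S$, and lies in $K$ away from $S$. Take them modulo $G(\Q)$ on the left, and on the right modulo the elements of $K$ that are diagonal at $S$. Since $\e_p\not\equiv\e_p^{-1}\pmod p$, this set projects bijectively onto the set of points of $\G\backslash\SL(\R)$ fixed by $a(T_t)$. Right translation by $a_p$ preserves it and commutes with the geodesic flow. Hence $\mathcal T$ permutes the prime geodesics of trace $t$.

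Throughout Sections \ref{traces} and \ref{homology}, $t$ is random with an admissible law, and $y$ is a uniform random point on these geodesics. \emph{Given $t$, the law of $y$ is invariant under the flow and under $\mathcal T$.}

Let $q=\prod_{p\in S}p^{2JR}=e^{o(T)}$. Let $\G_q\subseteq\G$ consist of the elements whose upper right entry vanishes modulo $q$, and put $Y_q=\G_q\backslash\SL(\R)$. Its volume is $\asymp q$. By the spectral gap it has a fundamental domain $\mathcal F\subset\SL(\R)$ within distance $O(\log q)=o(T)$ of the identity, for a left-invariant metric. The point $y$ projects to $Y_q$. We let $\tilde y\in\mathcal F$ be its lift and define $\g\in\G_q$ by $\tilde ya(T_t)=\g\tilde y$.

For $x\in\mathcal T$ the translate $x\chi_\theta$ is a character of $\G_q$, and $(x\chi_\theta)(\g)$ is the value of $\chi_\theta$ on the geodesic through $yx$. Likewise, if $f$ is a function on $\G\backslash\SL(\R)$, then $xf$ is a function on $Y_q$. We write $\mathcal Af$ for the mean of $xf$ over $x\in\mathcal T$.

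\subsection{Pairs of nearby geodesics}
\begin{lemma}\label{basic}
Let $y,y'$ be independent, let $\mathcal B\subset\SL(\R)$ be a fixed compact set, and let $T/4\le s\le(1/2+\delta)T$. The probability that $y'=yb$ in $Y_q$ for some $b\in\mathcal B$ with $\abs{b_{12}b_{21}}\le e^{-s}$ is $\ll_{\mathcal B}T^Ce^{-s}/q$.
\end{lemma}
\begin{proof}
Let $\g,\g'\in\G_q$ be the elements attached to $\tilde y$ and $\tilde yb$. Put $D=t^2-4$, $D'=t'^2-4$ and
\[
z=\tfrac12\tr\big((2\g-t)(2\g'-t')\big)\in\Z,\qquad\Delta=z^2-DD'.
\]
Computing at infinity gives $z=\sqrt{DD'}(1+2b_{12}b_{21})$. So, given $t,t'$, the integer $z$ lies in an interval of length $L\asymp X^2e^{-s}\ge X^{1-2\delta}$. The same computation at $S$ shows that $z$ lies in one residue class modulo $q$ and that $q\mid\Delta$.

If $\Delta=0$, the two axes share an endpoint, so they coincide. Then $y'$ lies on the orbit of $y$ within bounded time. This has probability $\ll T^CX^{-1-\e}\le e^{-s}/q$.

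If $\Delta\ne0$, then $\abs{b_{12}b_{21}}\gg X^{-4}$. For a given pair $(\g,\g')$, the positions of $y$ and $y'$ on the two axes then range over a set of area $O(T)$. By (i), each $\G$-conjugacy class of pairs contributes $\ll T^CX^{-2}$ to the probability conditional on $t,t'$. It remains to show that there are $\ll T^CL/q$ classes.

Pairs with the same $(t,t',z)$ are conjugate under $B^\times$. So their number of classes is $\ll\prod_pn_p$, where $n_p$ counts the possible maximal orders of $B_p$ containing one fixed pair. At ramified primes $n_p\le1$. At other primes let $V_i$ be the subtree of maximal orders $\mathcal O$ with $\g,\g'\in\Z_p+p^i\mathcal O$, and let $j$ be maximal with $V_j\ne\emptyset$. Then $p^{2j}$ divides $D$, $D'$ and $z$.

A non-scalar matrix modulo $p$ has at most two eigenlines, and only one if its eigenvalue is double. Hence $V_j$ is a path, and for $i<j$ every vertex of $V_i\setminus V_{i+1}$ is a leaf of $V_i$. A path of length $l$ in $V_0$ makes $\g,\g'$ simultaneously triangular modulo $p^l$, so $l\le v_p(\Delta)$. Thus $n_p\le3p^j(v_p(\Delta)+1)$, and $n_p\le1$ if $p\nmid\Delta$. For $p\in S$ we have $j=0$, and our order must be an end of a subpath of length $v_p(q)$. So $n_p\le2(v_p(\Delta/q)+1)$ there.

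Writing $\tau$ for the divisor function, the number of classes is therefore
\[
\ll\sum_{f^2\mid(D,D')}f\sum_{z:\,f^2\mid z}\tau(\Delta/q)^3.
\]
By (iii), the terms with $f>X^{1/4}$ give $X^{o(1)}(LX^{-1/4}+X^{1-3\delta})\ll L/q$. For $f\le X^{1/4}$ write $z=f^2z_1$ and $\Delta/q=f^4n$, where $n=(z_1^2-DD'f^{-4})/q$. Landreau's inequality \cite{La} gives
\[
\tau(n)^3\ll\sum_{l\mid n,\ l\le X^{1/20}}\tau(l)^C.
\]
Within its class modulo $q$, the density of $z_1$ with $p^i\mid n$ is at most $4p^{-\lceil i/2\rceil}$. It equals $p^{-i}$ for $p\in S$. As $z_1$ runs through an interval longer than $X^{1/4}$, the inner sum is $\ll\tau(f^4)^3T^CL/(qf^2)$. Summing over $f$ finishes the proof.
\end{proof}

\begin{lemma}\label{equi}
Let $r\ge C$. Let $\abs f\le1$ on $\G\backslash\SL(\R)$, and suppose that $f$ changes by at most $T^{-10}$ under right translation by $n^+(z)n^-(z')$ with $\abs z,\abs{z'}\le e^{-T/4}$. Then $\E\abs{\mathcal Af(y)-\int f}\ll T^{-10}$.
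\end{lemma}
\begin{proof}
We may replace $y$ by $ya(s)n^+(z)n^-(z')$, with $s\in[0,1]$ and $z,z'$ uniformly distributed. By Lemma \ref{basic}, the square of the $L^2$-norm of the density of this point on $Y_q$ is $\ll qe^{T/2}\cdot T^Ce^{-T/2}/q=T^C$. Applying \eqref{decay} at each prime of $S$ gives $\norm{\mathcal Af-\int f}\ll J^{-r/2}$. Now use Cauchy--Schwarz.
\end{proof}

By flow invariance, the lemma applies to any function of a geodesic arc of length at most $T/3$ whose Lipschitz constant is polynomial in $T$.

\subsection{A large sieve inequality}
In the following lemma the middle variable is nearly independent of each outer variable separately. Nothing more is assumed about their joint law.

\begin{lemma}\label{operator}
Let $U,V$ be sets with at most $n$ elements, with uniform measures, and let $\mu$ be a probability measure on a third space. Let $\rho(u,W,v)\ge0$ satisfy $\E_u\rho\le\Lambda$ and $\E_v\rho\le\Lambda$. Let $f_\xi(u)$, $b_\xi(W)$, $f'_\xi(v)$ be bounded by $1$ and depend on a random index $\xi$ with finitely many values. Suppose that for independent $\xi,\xi'$
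\begin{equation}\label{orth}
\abs{\textstyle\int b_\xi\overline{b_{\xi'}}\,d\mu}\le\lambda\quad\text{except with probability at most }\kappa.
\end{equation}
Then $\abs{\E_{\xi,u,v}\int\rho f_\xi b_\xi f'_\xi\,d\mu}\le\Lambda\sqrt{2(\lambda+n\kappa)}$.
\end{lemma}
\begin{proof}
Define $A:L^2(\xi)\to L^2(U)$ and $A':L^2(\xi)\to L^2(V)$ by $A\psi=\E_\xi\psi(\xi)f_\xi$ and $A'\psi=\E_\xi\psi(\xi)\overline{f'_\xi}$. Let $b=b(W)$ be multiplication by $b_\xi(W)$ on $L^2(\xi)$. By Schur's test the kernel $\rho(\cdot,W,\cdot)$ has operator norm at most $\Lambda$. In terms of Schatten norms, our expression is thus at most $\Lambda\int\norm{AbA'^*}_1d\mu$.

The operators $P=AA^*+1/n$ and $P'=A'A'^*+1/n$ have trace at most $2$. H\"older's inequality with exponents $4,2,4$ gives
\[
\norm{AbA'^*}_1^2\le2\big\lVert P^{-1/4}AbA'^*P'^{-1/4}\big\rVert_2^2=2\tr(HbH'b^*),
\]
where $H=A^*P^{-1/2}A$ and $H'=A'^*P'^{-1/2}A'$. The kernels of $H$ and $H'$ have $L^2$-norm at most $1$ and are bounded by $\sqrt n$. By \eqref{orth}, the $\mu$-integral of the last trace is at most $\lambda+n\kappa$.
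\end{proof}

We apply this by cutting the geodesic into three pieces. Let $\ell\le\delta T$, $k\ge1$ and $0<\varrho\le1$. Put $s_i=s_0+i\ell/k$ for $0\le i\le k$, where $s_0=(T-\ell)/2+o(T)$. Let $\mathsf e_0,\dots,\mathsf e_k$ be independent and uniform in the ball of radius $\varrho$ about the identity of $\SL(\R)$. Define $\g_1,w,\g_2\in\G_q$ and $W=(z_0,\dots,z_k)$ by
\begin{equation}\label{cut}
z_i=\g_1^{-1}\tilde ya(s_i)\mathsf e_i,\qquad z_0\in\mathcal F,\qquad z_k\in w\mathcal F,\qquad\g=\g_1w\g_2.
\end{equation}
Thus $w$ is a function of $W$. We compare $W$ with the law $\mu$ of the following random walk. The point $z_0$ is uniform in $\mathcal F$. The steps $z_i^{-1}z_{i+1}$ are independent and uniform among the elements that move the base point of $\HH$ by at most $\ell/k+2$.

\begin{proposition}\label{sieve}
Let $f_\xi,b_\xi,f'_\xi$ be bounded by $1$, and assume \eqref{orth} for this $\mu$. For every event $\mathcal E$,
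\[
\abs{\E\,1_{\mathcal E}\,\E_\xi f_\xi(\g_1)b_\xi(W)f'_\xi(\g_2)}\le e^{o(T)}(C/\varrho)^{3k+3}(\lambda+e^T\kappa)^{1/4}.
\]
\end{proposition}
\begin{proof}
The elements $\g_1$ and $\g_2$ lie in sets $U$ and $V$ with at most $e^{s_0+o(T)}$ and $e^{T-s_k+o(T)}$ elements.

Let $y'$ be an independent copy of $y$, and suppose that $\tilde y'a(s_k)=\tilde ya(s_k)b$ with $b$ within distance $2$ of the identity. Then $a(s_k)ba(-s_k)=\tilde y^{-1}\tilde y'$ has entries at most $e^{o(T)}$, so $\abs{b_{12}}\le e^{o(T)-s_k}$. By Lemma \ref{basic} this has probability at most $e^{o(T)-s_k}$. By Markov's inequality we may discard a set of $y$ of probability at most $1/\Lambda$, after which $\tilde ya(s_k)$ lies in any given unit ball with probability at most $\Lambda e^{o(T)-s_k}$.

The density of $(\g_1,W)$ with respect to counting measure and Haar measure is then at most $\Lambda(C/\varrho)^{3k+3}e^{o(T)-s_k}$. On its support, the product of $\mu$ and the uniform measure on $U$ has density at least $C^{-k}e^{-s_0-\ell-o(T)}$. Since $s_k=s_0+\ell$, the ratio of the two densities is at most $\Lambda e^{o(T)}(C/\varrho)^{3k+3}$.

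We also have $z_i=w\g_2\tilde ya(s_i-T_t)\mathsf e_i$. The same argument, run backwards with the point $\tilde ya(s_0-T_t)$, gives the same bound for $(W,\g_2)$. Restricting to $\mathcal E$ only lowers the densities. By Lemma \ref{operator} our expression is at most
\[
2/\Lambda+\Lambda e^{o(T)}(C/\varrho)^{3k+3}(\lambda+e^T\kappa)^{1/2}.
\]
Take $\Lambda=(\lambda+e^T\kappa)^{-1/4}$.
\end{proof}

\section{Detecting geodesics with a given homology}\label{homology}
By orthogonality of characters,
\begin{equation}\label{fourier}
\frac{m_\alpha(t)}{m(t)}=\int_{\R^{2g}/\Z^{2g}}\Phi_t(\theta)e^{-2\pi i\ip\theta\alpha}\,d\theta.
\end{equation}
We bound $\Phi_t$ away from $Z$ and evaluate it near $Z$.

\subsection{Away from the congruence characters}
\begin{proposition}\label{minor}
There are $r_1$ and $c_2>0$, depending only on $M$ and $\e$, such that for $r=r_1$ and all $\theta$
\[
\E\abs{\Phi_t(\theta)}\ll T^{-g-1}+\exp\big(-c_2T\nn{\nabla_S\chi_\theta}^2\big).
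\]
\end{proposition}
\begin{proof}
Put $d=\nn{\nabla_S\chi_\theta}^2$. We may assume that $dT\ge2C_1$. For a constant $\beta>0$ to be chosen, let
\[
n=\big\lceil\max(C_1/d,\ \beta T/\log T)\big\rceil\le T.
\]
Let $\xi=\sum_{i=1}^n(x_i-x_i')\chi_\theta$, where the $x_i,x_i'$ are independent and uniform in $\mathcal T$. We regard $\xi$ as a character of $\G_q$. By $\mathcal T$-invariance and Jensen's inequality,
\[
\big(\E\abs{\Phi_t(\theta)}\big)^{2n}\le\E\abs{\E_{x\in\mathcal T}(x\chi_\theta)(\g)}^{2n}=\E\,\E_\xi\,\xi(\g_1)\xi(w)\xi(\g_2),
\]
where we use \eqref{cut} with $\ell=\delta T$ and $k=\varrho=1$.

We check \eqref{orth} for $b_\xi(W)=\xi(w)$. The character $\xi-\xi'$ involves $4n$ independent points of $\mathcal T$. For $r\ge8$, the probability that more than $n$ of them repeat an earlier one is at most
\[
\kappa=2^{4n}(4n/J^r)^n\le T^{-rn/4}\le e^{-r\beta T/4}.
\]
Otherwise at least $2n$ points occur exactly once, and $\nn{\xi-\xi'}\ge c_1$ by Proposition \ref{gap}.

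Let $f$ be the function on $\SL(\R)$ that transforms by $\xi-\xi'$ and equals $1$ on $\mathcal F$. Then $\int b_\xi\overline{b_{\xi'}}\,d\mu=\ip{\mathcal Pf}{f}$, where $\mathcal P$ is the transition operator of the walk. This operator averages over $\operatorname{SO}_2$ and then over discs of radius $\ell+2$. By Lemma \ref{normlemma}(i) we may take $\lambda=Ce^{-c_3\delta T}$, where $0<c_3\le1$ depends only on $M$.

If $r\ge8/\beta$, Proposition \ref{sieve} now gives $\E\abs{\Phi_t(\theta)}\le e^{-c_3\delta T/10n}$ for large $T$. Choose $\beta=c_3\delta/(20(g+1))$ and $r_1=\lceil8/\beta\rceil$.
\end{proof}

\subsection{Near the congruence characters}
\begin{proposition}\label{major}
For $U,\eta>0$ there is $r_2$ such that, for $r=r_2$, large $T$, $\theta_0\in Z$ and $\abs\zeta\le U$,
\[
\E\abs{\Phi_t(\theta_0+\zeta/\sqrt T)-\Phi_t(\theta_0)e^{-2\pi^2\sigma^2\ip\zeta{N\zeta}}}\le\eta.
\]
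\end{proposition}
\begin{proof}
We use Stein's method in the form given by Bolthausen \cite{Bo}. Here the constants in $O(\cdot)$ depend only on $M$ and $U$, provided $T$ is large.

Let $F$ be the value of the form $2\pi\ip\zeta\omega$ on unit tangent vectors, and put $F_s=F(\cdot\,a(s))$. As $F$ is the real part of a lowest weight vector of weight two, $\ip{F_s}{F}=\norm F^2\cosh^{-2}(s/2)$. Hence
\[
V:=\int_\R\ip{F_s}{F}\,ds=4\norm F^2=4\pi^2\sigma^2\ip\zeta{N\zeta}.
\]
Fix a large multiple $n\ge1/\delta$ of $3$. Put $\ell=T/n$ and
\[
H_j=T^{-1/2}\int_{(j-1)\ell}^{j\ell}F_s(y)\,ds,\qquad H=\sum_{j=1}^nH_j.
\]
The geodesic flow is exponentially mixing of all orders. So under Haar measure the joint moments of the $H_j$ tend to those of independent centered Gaussians of variance $V/n$; see \cite{BEG,BG}. Applying Lemma \ref{equi} to each third of the geodesic, we get
\begin{equation}\label{lindeberg}
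\E\Big|\sum_jH_j^2-V\Big|+\sum_j\E\abs{H_j}^3=O(n^{-1/2}).
\end{equation}

Let $\Omega$ be $\chi_{\theta_0}(\g)$ times any function of $t$ of modulus one. It is invariant under the flow. It is also invariant under $\mathcal T$, because $\chi_{\theta_0}$ is a character of $K_\Sigma$. We claim that, if $r$ is large in terms of $n$,
\begin{equation}\label{martingale}
\E\,\Omega H_je^{i\tau(H-H_j)}=O(n^{-3/2}),\qquad0\le\tau\le1.
\end{equation}
Granting this, put $\psi(\tau)=\E\,\Omega e^{i\tau H}$. We have $e^{i\tau H}=e^{i\tau(H-H_j)}+i\tau H_je^{i\tau H}+O(H_j^2)$. So \eqref{lindeberg} and \eqref{martingale} give $\psi'=-\tau V\psi+O(n^{-1/2})$, and therefore $\psi(1)=e^{-V/2}\psi(0)+O(n^{-1/2})$. Since $\chi_{\zeta/\sqrt T}(\g)=e^{iH}+O(T^{-1/2})$, a suitable choice of the function of $t$ proves the proposition.

We turn to \eqref{martingale}. By flow invariance we may move the $j$th block to $I=[(T-\ell)/2,(T+\ell)/2]$. Put
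\[
\Psi(y)=\exp\Big(i\tau T^{-1/2}\int_{[0,T_t]\setminus I}F_s(y)\,ds\Big),\qquad\varphi(y,s)=\E_{x\in\mathcal T}F_s(yx)\Psi(yx).
\]
By $\mathcal T$-invariance it suffices to show that $T^{-1/2}\E\abs{\int_I\varphi(y,s)\,ds}=O(n^{-3/2})$.

Let $I(y)$ be the set of $s\in I$ with $\abs{\varphi(y,s)}>1/T$. The other $s$ contribute at most $T^{-1/2}$. By Cauchy--Schwarz in $x$,
\[
\Big|\int_{I(y)}\varphi(y,s)\,ds\Big|^2\le V\abs{I(y)}+\iint_{I\times I}\abs{\mathcal A(F_sF_{s'})(y)-\ip{F_s}{F_{s'}}}\,ds\,ds'.
\]
The double integral has expectation $o(1)$ by Lemma \ref{equi}. It thus remains to prove that $\E\abs{I(y)}\le\beta\ell$, where $\beta=n^{-2}$.

Suppose not. Let $k=\lfloor\ell/(L\log T)\rfloor$ with $L$ a large constant, so that $C^k=e^{o(T)}$ and $T^k=e^{\ell/L+o(T)}$. There is $s_0$ within $\ell/k$ of the left end of $I$ such that the expected number of $i<k$ with $s_i\in I(y)$ exceeds $\beta k$. So there is a fixed set $\mathcal I$ of at least $\beta k/2$ indices such that, with probability at least $e^{-o(T)}$, we have $s_i\in I(y)$ for all $i\in\mathcal I$.

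Use \eqref{cut} with $\varrho=T^{-2}$. Let $P_0,P_1,P_2\in\HH$ be the base points of $\tilde ya(s)$ at $s=0$, $(T-\ell)/2$ and $(T+\ell)/2-T_t$. As $xF$ comes from a closed form, $\Psi(yx)$ is a function of $(P_0,P_1)$ times a function of $(P_2,P_0)$. The points $P_0$, $\g_1^{-1}P_1$ and $\g_2P_2$ lie in a fixed disc of radius $o(T)$. At the cost of a factor $e^{-o(T)}$ in probability, we may fix them to within $T^{-2}$. Then
\[
\Psi(yx)=f_x(\g_1)f'_x(\g_2)+O(T^{-2})
\]
with functions $f_x,f'_x$ of modulus one. So $\varphi_i=\E_xf_x(\g_1)(xF)(z_i)f'_x(\g_2)$ has modulus at least $1/2T$ for all $i\in\mathcal I$. Fixing also the quadrant of $\prod\varphi_i$, we obtain an event $\mathcal E$ with
\begin{equation}\label{lower}
\Big|\E\,1_{\mathcal E}\prod_{i\in\mathcal I}\varphi_i\Big|\ge e^{-\ell/L-o(T)}.
\end{equation}

This expectation has the form treated in Proposition \ref{sieve}, with $\xi=(x_i)_{i\in\mathcal I}$ and $b_\xi(W)=\prod_{i\in\mathcal I}(x_iF)(z_i)$. Rescaling to $\abs F\le1$ costs $e^{o(T)}$. Except with probability
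\[
\kappa\le2^kJ^{-r\abs{\mathcal I}/2}\le e^{o(T)-r\beta\ell/8L},
\]
we have $x_i\ne x_i'$ for at least half of the $i\in\mathcal I$. For these, \eqref{decay} shows that $F^{(i)}=(x_iF)(x_i'F)$ has mean at most $2^{-R/5}$ in absolute value.

On $L^2(Y_q)$ the transition operator $\mathcal P$ of the walk is within $Ce^{-c\ell/k}$ of the projection onto the constants. Hence $\norm{\mathcal PF^{(i)}\mathcal P}\le Ce^{-c\ell/k}$ for such $i$. Among these indices we can choose at least $\beta k/8-2$ that are non-adjacent and satisfy $0<i<k$. So \eqref{orth} holds with $\lambda=e^{o(T)-c\beta\ell}$.

If $r\ge24Ln/\beta$, Proposition \ref{sieve} bounds the left side of \eqref{lower} by $e^{6\ell/L-c\beta\ell/4+o(T)}$. For $L$ large in terms of $\beta$ this is a contradiction.
\end{proof}

\subsection{A local limit theorem}
\begin{proof}[Proof of the first assertion of Theorem \ref{single}]
Call a set $\mathcal S$ of primes outside $\Sigma$ \emph{generic} if every non-zero $\xi\in\mathcal X$ of finite order has $a_p\xi\ne\xi$ for infinitely many $p\in\mathcal S$. Let $\mathcal S$ be generic. For every $\theta\notin Z$ of finite order we can choose, one prime at a time, a set $S\subset\mathcal S$ of size $r_1$ with $\nabla_S\chi_\theta\ne0$. The groups $Z_S\supseteq Z$ are finite by Lemma \ref{isogeny}. So finitely many such sets $S_i$ satisfy $\bigcap Z_{S_i}=Z$.

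By \eqref{linear} we have $\max_i\nn{\nabla_{S_i}\chi_\theta}\gg\dist(\theta,Z)$, where constants now depend on $\mathcal S$. If the law of $t$ is admissible for all the $S_i$, Proposition \ref{minor} gives
\[
\E\abs{\Phi_t(\theta)}\ll T^{-g-1}+e^{-c'T\dist(\theta,Z)^2}
\]
for some $c'>0$. Choose $U$ so large that, for large $T$, the region $\dist(\theta,Z)>U/\sqrt T$ contributes at most $\eta T^{-g}/8$ to $\int\E\abs{\Phi_t}$, and likewise to the Gaussian integrals. Then choose a further set of $r_2$ primes in $\mathcal S$ and apply Proposition \ref{major} on the remaining region. Let $S^*$ be the union of all these sets. Since
\[
T^{-g}\int_{\R^{2g}}e^{-2\pi^2\sigma^2\ip\zeta{N\zeta}}e^{-2\pi i\ip\zeta\alpha/\sqrt T}\,d\zeta=G_T(\alpha),
\]
formula \eqref{fourier} shows that the left side of \eqref{llt} has expectation less than $\eta$, for large $X$ and every law admissible for $S^*$.

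Hence fewer than $X^\e$ integers in $[X,2X]$ satisfy (i)--(iii) for $S^*$ and violate \eqref{llt}. Otherwise the uniform law on them would be admissible. Summing over dyadic intervals, there are $O(X^\e)$ exceptions among the $t\le X$ that satisfy (i) and split at $S^*$. Call a finite set of primes \emph{good} if it has this last property. We have shown that every generic set contains a good set.

For $t$ uniform in $\widehat\Z$, the events that $t$ splits at $p\notin\Sigma$ are independent and have probability $(p-3)/2p\ge1/4$. For $t$ the trace of a Haar random element of $K$ they are also independent, with probability $(p-3)/(2p-2)$. There are only countably many $\xi$ of finite order. So by Lemma \ref{csp} the set of split primes is almost surely generic in both cases.

For large $P$, the split primes up to $P$ therefore contain a good set with probability at least $1-\eta$. This condition defines $\mathcal R$. We record that the elements of $K$ with trace in $\mathcal R$ have measure at least $1-\eta$.
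\end{proof}

\section{Densities in short intervals}
Let $e^{-(1/2-\e)T}\le h\le1$, and let $I$ be the set of integers $t$ with $T<T_t\le T+h$. Then $I\subset[X,2X]$ and $\abs I\asymp hX\ge X^{2\e}$. We call $\sum_{t\in I'}m(t)/\pi(T,h)$ the \emph{mass} of a set $I'\subseteq I$. The congruence characters are handled by the following variant of Bykovskii's theorem.

\begin{lemma}\label{bykovskii}
For every locally constant class function $f$ on $K$, the sum of $f(\g)$ over the prime geodesics with trace in $I$ is $(\int_Kf+o(1))(e^h-1)e^T/T$. Moreover $m(t)\le t^{1+o(1)}$, and every $I'\subseteq I$ has mass $\ll(\abs{I'}/\abs I)^{1/2}+X^{-\e/2}$.
\end{lemma}
\begin{proof}
For this proof enlarge $\Sigma$ so that $f$ factors through $K_\Sigma$. Let $\sigma_\Sigma$ be the density of the image of $f(k)\,dk$ under the trace on $K_\Sigma$. It is bounded and almost everywhere continuous, with mean $\int_Kf$. For $p\notin\Sigma$ let $\sigma_p$ be the density of the trace on $K_p$, which has mean $1$. With $D=t^2-4$, we have $\sigma_p(t)=(1-(\frac Dp)/p)^{-1}$ if $p\nmid D$, and $\sigma_p(t)=1+O(1/p)$ always.

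Write $l_\g^0$ for the primitive length. The class number formula, in Siegel's form, reads
\begin{equation}\label{siegel}
\sum_{\{\g\}:\,\tr\g=t}l_\g^0f(\g)=c_M\sqrt D\,\sigma_\Sigma(t)\prod_{p\notin\Sigma}\sigma_p(t)+u(t),
\end{equation}
where $c_M>0$ and the product is taken in increasing order; see \cite{LL,AR}. The unstable term $u(t)$ is bounded by the first term with $\abs f$ in place of $f$. It vanishes if some $p\notin\Sigma$ ramifies in $\Q(\sqrt D)$, since $\operatorname{GL}_2(\Z_p)$ then interchanges the two local conjugacy classes. So $u(t)\ne0$ for only $O(T)$ values of $t\le2X$. Formula \eqref{siegel} gives $m(t)\le t^{1+o(1)}$. It follows that the non-primitive classes contribute at most $t^{1/2+o(1)}$ to it.

For $A$ large in terms of $\e$, all but $O(X^{\e/2})$ primitive characters $\chi$ of conductor at most $4X^2$ satisfy $L(1,\chi)\sim\prod_{p\le T^A}(1-\chi(p)/p)^{-1}$; see \cite[Proposition 2.2]{GS}. Each $\chi$ arises from $O(T)$ values of $t$. So for all but $O(X^\e)$ values we may truncate the product in \eqref{siegel} at $T^A$. The exceptional values have negligible total weight.

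Each $\sigma_p$ lies between two functions of $t\bmod p$ that are $1+O(1/p)$ and have mean $1+O(1/p^2)$. Consider a product of such functions over $P<p\le T^A$, or its square, and expand it into terms periodic modulo squarefree numbers $n$. The terms with $n>X^\e$ contribute $o(1)$ by Rankin's trick. The others may be averaged over complete periods, with total error $o(1)$. Hence $\prod_{P<p\le T^A}\sigma_p(t)-1$ has mean square $O(1/P)+o(1)$ on $I$.

The product of the remaining factors is bounded for fixed $P$, and its mean on $I$ is $\int_Kf+o(1)$. Letting $P\to\infty$ gives the asymptotic formula up to a constant factor, which is determined by \eqref{pgt}. For fixed $P$ we see that the truncated product is bounded in mean square. The last assertion follows by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and end of the proof of Theorem \ref{single}]
Fix $0<\eta<1$. Let $I'$ be the set of $t\in I$ with $m(t)>0$ that violate \eqref{llt}. By Lemma \ref{bykovskii}, the $t\notin\mathcal R$ have mass at most $\eta+o(1)$, any $O(X^\e)$ values have mass $O(X^{-\e/2})$, and the $t$ violating (i) have mass $O(T^{-g-1})$. So $I'$ has mass at most $\eta+o(1)$. As $\eta$ may be decreased, this finishes the proof of Theorem \ref{single}.

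Lemma \ref{bykovskii}, applied to the $\chi_\theta$ with $\theta\in Z$, shows that the mean of $\mathfrak S_t(\alpha)$ with respect to mass is $1+o(1)$. Thus the $t\notin I'$ contribute $G_T(\alpha)+O(\eta T^{-g})$ to $\pi_\alpha(T,h)/\pi(T,h)$. It remains to show that the geodesics with trace in $I'$ do not concentrate in one class.

Let $S(t)$ consist of the first $r_1$ primes outside $\Sigma$ at which $t$ splits, and let $P(t)$ be the largest of them. For $P\le(\log T)^3$, the Chinese remainder theorem and Lemma \ref{bykovskii} show that the $t$ with $P(t)>P$ have mass
\begin{equation}\label{tail}
\ll e^{-cP/\log P}.
\end{equation}
Remove from $I'$ the $t$ that violate (i) or (iii), or have $P(t)>(\log T)^3$. Sort the others according to $S(t)$, and remove the groups of mass less than $X^{-\e/2}$. The total mass removed is $o(T^{-g})$.

On each remaining group, normalized mass is an admissible law for the corresponding $S$. The map $A_S$ preserves Haar measure on the torus. So \eqref{fourier}, Proposition \ref{minor} and Lemma \ref{isogeny} give, with $P=\max S$,
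\[
\E\,\frac{m_\alpha(t)}{m(t)}\ll T^{-g-1}+\int\exp\big(-c\,c_2TP^{-6r_1}\dist(\theta,Z)^2\big)\,d\theta\ll P^{6r_1g}T^{-g}.
\]
By \eqref{tail}, all moments of $P(t)$ on these groups are bounded with respect to mass. By Cauchy--Schwarz, $I'$ therefore contributes $O(\sqrt\eta\,T^{-g})$, with a constant independent of $\eta$ and $\alpha$. Letting $\eta\to0$ proves the first statement of Theorem \ref{main}. The second follows from Lemma \ref{bykovskii} with $f=1$, since $2\pi\sigma^2=1/(g-1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sets}]
We have $\sum_\alpha G_T(\alpha)\to1$, and all but an arbitrarily small part of this sum comes from $O(T^g)$ classes. So Theorem \ref{main} implies
\[
\sum_{\alpha\in\Z^{2g}}\abs{\frac{\pi_\alpha(T,h)}{\pi(T,h)}-G_T(\alpha)}\to0.
\]
Partial summation gives $\sum_{\alpha\in A}G_T(\alpha)\to d(A)$, as in \cite[Lemma 2.11]{PR}.
\end{proof}

\end{document}
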